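\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,array,enumitem,float,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Gluing Noncrossing Families:\\
A Constant-Factor Approximation for Coloring Circle Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimum coloring of circle graphs: given chords of a circle, partition
them into as few noncrossing families as possible. We give a deterministic
polynomial-time algorithm with a constant approximation ratio. This improves the
$O(\log\omega)$ ratio that follows from the work of Davies [Proc.\ AMS 2022],
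where $\omega$ is the clique number. The algorithm rounds a fractional coloring,
so the chromatic and fractional chromatic numbers of a circle graph are within a
constant factor of each other. The same ratio holds for book embedding with a
prescribed vertex order.

Our algorithm adapts an idea of Tong and Xu from throughput maximization: a
noncrossing structure on a sequence of blocks can be assembled from consistent
information about triples of blocks. We project a fractional coloring onto counts
indexed by such triples. A matching then partitions the chords into nested chains
while nearly preserving these counts, and the chains are glued into color classes.
A second exchange step makes few old colors appear in most short intervals, which
allows one palette to be reused at every scale.
\end{abstract}

\section{Introduction}\label{sec:introduction}

\emph{Circle graph coloring} is a classical partitioning problem, with applications
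to sorting with parallel stacks and to book embeddings \cite{EI71,GJMP80}. We are
given $n$ chords of a circle with distinct endpoints. After cutting the circle
open, each \emph{chord} is an open interval $e=(\ell_e,r_e)$ of the real line. Two
chords $e,f$ \emph{cross} if $\ell_e<\ell_f<r_e<r_f$ or $\ell_f<\ell_e<r_f<r_e$.
The \emph{circle graph} has the chords as vertices and the crossing pairs as edges.
A \emph{coloring} partitions the chords into \emph{noncrossing families}, in which
any two chords are nested or disjoint. The goal is to minimize the number of
families. If only the graph is given, a chord representation can be found in
polynomial time \cite{Spinrad94}.

Let $\chi$ be the chromatic number and $\omega$ the clique number. A
\emph{fractional coloring} gives nonnegative weights to noncrossing families so
that the families containing any one chord have total weight at least one. Its
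\emph{value} is the sum of the weights. The least value is the \emph{fractional
chromatic number} $\chi_f$, and $\omega\le\chi_f\le\chi$. We prove the following.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm
that colors every circle graph with at most $C\lceil\chi_f\rceil$ colors. In
particular, circle graph coloring has a $C$-approximation algorithm.
\end{theorem}

We have not optimized $C$, and the value given by our proof is large. Apart from
that value, the theorem is best possible. Deciding whether four colors suffice is
NP-complete \cite{Unger88}, so no ratio below $5/4$ is possible unless
$\mathrm{P}=\mathrm{NP}$.

We first review the earlier guarantees and the ideas behind them.

Garey, Johnson, Miller, and Papadimitriou \cite{GJMP80} proved the problem NP-hard
in 1980. A simple approximation starts from the chords that contain a fixed point.
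They form a permutation graph, which can be colored with $\omega$ colors. Choosing
a median point and recursing on both sides uses $O(\omega\log n)$ colors; see
\v{C}ern\'y \cite{Cerny07}.

Gy\'arf\'as \cite{Gyarfas85} showed that $\chi$ is bounded by a function of
$\omega$. His bound and its successive improvements
\cite{Kostochka88,KK97,Cerny07} are exponential. Davies and McCarty \cite{DM21}
proved $\chi\le7\omega^2$. They insert points, called \emph{pillars}, and color
each chord when it first contains a pillar. An extremal argument shows that a
bounded number of new pillars suffices to leave few old colors between any two
consecutive pillars. These gaps can then be colored recursively with the same
palette.

Davies \cite{Davies22} refined this method to obtain $\chi=O(\omega\log\omega)$.
The proof is constructive and gives an $O(\log\omega)$-approximation. To our
knowledge this was the best ratio known, and the existence of a constant ratio was
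open. The logarithm comes from coloring the chords that contain one of
$\omega^{O(1)}$ new pillars by binary subdivision, with fresh colors at each level.

No comparison with $\omega$ can remove this loss, since some circle graphs have
$\chi=\Omega(\omega\log\omega)$ \cite{Kostochka88,Davies22}. The fractional
chromatic number is a stronger bound, but sampling families from a fractional
coloring leaves some chords uncovered. These need not be easier to color than the
original instance. For example, replace each of $\omega$ pairwise crossing chords
by many parallel copies. Deleting a random $99\%$ of the copies typically leaves
the clique number unchanged. Our rounding therefore covers every chord exactly and
allows errors only in a small set of aggregate counts.

\subsection{Sketch of our approach}

Tong and Xu \cite{TX26} study throughput maximization on a time line divided into
blocks. They observe that a noncrossing family of block pairs extends to a
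triangulation. Distributions on its triangles can be glued along a tree as soon as
they agree on shared pairs of blocks. They also show that it can suffice to
coordinate a small \emph{projection} of each configuration and to recover the
remaining details separately. We use both ideas. In our problem, the triangulation
varies from one color class to another, and we must construct many integral classes
that together contain every chord.

Put $k=\lceil\chi_f\rceil$. First suppose that the line is divided into
$M\approx k^{1/10}$ blocks and that no chord has both endpoints in one block. We
call such an instance a \emph{batch}. At the cost of a constant factor, each family
of the fractional coloring consists of \emph{chains} that use disjoint sets of
blocks. A chain is a nested set of chords whose left endpoints share a block. The
blocks that a chain skips form its \emph{gaps}, and other chains may be placed in
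these gaps (Figure~\ref{fig:chain}).

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=1.45cm,y=0.9cm,font=\small]
  \foreach \i in {1,...,8}{
    \draw[gray!65,fill=gray!10] (\i-1,-0.55) rectangle (\i,0);
    \node at (\i-0.5,-0.28) {$B_{\i}$};
  }
  \draw[blue!70!black,thick] (0.2,0) .. controls (0.2,3.1) and (7.7,3.1) .. (7.7,0);
  \draw[blue!70!black,thick] (0.45,0) .. controls (0.45,2.6) and (7.3,2.6) .. (7.3,0);
  \draw[blue!70!black,thick] (0.75,0) .. controls (0.75,1.5) and (3.5,1.5) .. (3.5,0);
  \draw[orange!85!black,thick] (1.5,0) .. controls (1.5,0.7) and (2.5,0.7) .. (2.5,0);
  \draw[orange!85!black,thick] (4.3,0) .. controls (4.3,1.2) and (6.5,1.2) .. (6.5,0);
  \draw[orange!85!black,thick] (4.7,0) .. controls (4.7,0.6) and (5.5,0.6) .. (5.5,0);
\end{tikzpicture}
\caption{The blue chain has span $(1,8)$ and gaps $(1,4)$ and $(4,8)$. Its step
from right block $B_8$ to right block $B_4$ is recorded by the triple $(1,8,4)$.
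Any chain whose span lies in a gap may be placed there, whatever the positions of
its endpoints within their blocks.}
\label{fig:chain}
\end{figure}

Two consecutive chords of a chain determine a triple of blocks: their common left
block and their two right blocks. The numbers of spans and gaps of each kind are
determined by the numbers of these triples. We show that any partition into chains
with nearly the same triple counts as the fractional coloring can be glued into
$O(k)$ color classes. A partition into chains is a bipartite matching, and there
are at most $M^3$ counts. We round the fractional matching while changing each
count by only $O(M^2\sqrt k)$. This colors a batch with $O(k)$ colors.

A constant number of rounds of batches can handle $k^{O(1)}$ pillars. This replaces
the binary subdivision in \cite{Davies22}. One difficulty remains. The extremal
argument that permits colors to be reused requires a specially ordered coloring,
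which our rounding does not produce. We restore the order afterwards by exchanging
successors among chords that join the same two blocks. This needs no new colors.
The order may still fail at $k^{O(1)}$ points, and we make these points pillars.

Table~\ref{tab:framework} lists what is inherited and what is changed.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.15\linewidth}
                  >{\raggedright\arraybackslash}p{.38\linewidth}
                  >{\raggedright\arraybackslash}p{.40\linewidth}@{}}
\toprule
Ingredient & Earlier work & This paper\\
\midrule
Gluing & Consistent distributions on the triangles of one triangulation
\cite{TX26}. & Nearly consistent counts, glued into $O(k)$ different noncrossing
families.\\
Projection & Tracked job identities; configurations are recovered by conditional
sampling \cite{TX26}. & Triples of blocks; chords are recovered by a matching.\\
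New pillars & Binary subdivision, with $O(\log\omega)$ palettes \cite{Davies22}. &
$M$-ary subdivision, with $O(1)$ palettes.\\
Reuse of colors & An extremal bound for a specially constructed coloring
\cite{DM21,Davies22}. & The same kind of bound, after re-sorting an arbitrary
coloring of a batch.\\
\bottomrule
\end{tabular}
\caption{Comparison with the two frameworks on which we build.}
\label{tab:framework}
\end{table}

\subsection{Related work}

In a \emph{book embedding}, the vertices of a graph lie on a line and the edges are
divided into noncrossing \emph{pages}. For a prescribed vertex order, minimizing
the number of pages is circle graph coloring: split each vertex into nearby points,
one per incident edge, ordered so that these edges do not cross. Thus
Theorem~\ref{thm:main} gives a constant ratio for that problem as well.

Rounding a fractional coloring has also been used for circular-arc graphs
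\cite{Kumar01} and recently for unit disk graphs \cite{FD26}. In both classes
$\chi=O(\omega)$, so the aim there is to improve a constant.

Our matching lemma cuts alternating paths and patches the pieces together. This
technique comes from work on budgeted matchings \cite{BBGS11,CVZ11,GRSZ14}. We need
an additive error that is independent of the size of the matching, and we prove the
required version directly. The counting argument in Lemma~\ref{lem:incidence}
follows \cite{DM21,Davies22} and is related to a theorem of Capoyleas and Pach
\cite{CP92}.

The framework of \cite{TX26} extends that of Armbruster, Grandoni, Tinguely, and
Wiese \cite{AGTW26}, who match jobs to sampled execution slots. The ratio for
throughput has since been improved further \cite{CKKMOS26}. We do not use the
theorems of these papers.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces batches and chains and proves the gluing lemma.
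Section~\ref{sec:rounding} colors a batch and sorts its colors.
Section~\ref{sec:implementation} gives the recursion and proves
Theorem~\ref{thm:main}.

\section{Blocks and fractional colorings}\label{sec:prelim}

A maximum-weight noncrossing family can be found in polynomial time by dynamic
programming over intervals of endpoints \cite{Gavril73}. This is a separation
oracle for the dual of the fractional coloring LP. The ellipsoid method therefore
finds, in polynomial time, an optimal fractional coloring with polynomially many
nonzero rational weights \cite{GLS88}. Fix such a solution. Its restriction to any
subset of the chords is again a fractional coloring. Assume $n\ge1$, and set
\[
  k:=\lceil\chi_f\rceil,\qquad M:=\max\{2,\lceil k^{1/10}\rceil\}.
\]
Then $\omega\le k\le M^{10}$ and $M\le2k^{1/10}$. All constants hidden in
$O(\cdot)$ are absolute.

\subsection{Batches, bands, and fans}

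A \emph{batch} is a set of chords together with disjoint open intervals
$B_1,\ldots,B_M$, called \emph{blocks} and listed from left to right, such that
each chord has its endpoints in two different blocks. Some blocks may be empty. For
$a<b$, the \emph{band} $(a,b)$ consists of the chords with $\ell_e\in B_a$ and
$r_e\in B_b$. We call $a$ their \emph{left block} and $b$ their \emph{right block}.
Chords from bands $(a,b)$ and $(a',b')$ with $a<a'<b<b'$ always cross. Chords with
the same left block always intersect, so they either cross or are nested.

A noncrossing family in a batch is a \emph{left fan family} if
\begin{enumerate}[label=(\alph*),nosep]
\item no block contains both a left endpoint and a right endpoint of the family; and
\item any two chords with the same right block have the same left block.
\end{enumerate}
A \emph{right fan family} is the mirror image. Both properties pass to subfamilies.
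An \emph{exact cover} of a set of chords is a fractional coloring of that set in
which every chord has total weight exactly one.

The next lemma is a variant of the familiar decomposition of an outerplanar graph
into star forests \cite{HMS96}.

\begin{lemma}\label{lem:fans}
In polynomial time, a batch can be split into two parts, one with an exact cover by
left fan families and one with an exact cover by right fan families. Each cover has
value at most $4k$.
\end{lemma}

\begin{proof}
Let $F$ be a noncrossing family, and consider the bands that it meets. Call such a
band $(a,b)$ \emph{leftmost} if $F$ meets no band $(a',b)$ with $a'<a$. Every block
is the right block of at most one leftmost band. These bands therefore form a
rooted forest on the blocks, in which $a$ is the parent of $b$. Split their chords
by the parity of the depth of $a$. Both resulting families satisfy (a) and (b).

If $(a,b)$ is not leftmost, then $F$ meets some band $(a',b)$ with $a'<a$. It then
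meets no band $(a,b')$ with $b'>b$, because $a'<a<b<b'$ would give a crossing. The
mirror argument splits the remaining chords into two right fan families.

Replace each family of the fractional coloring by its four parts, each with the
original weight. The left fan families have total weight at most $2k$, and so do
the right fan families. Every chord receives weight at least $1/2$ from one of the
two kinds; assign it to such a kind. Double all weights, and delete each chord from
the families of the other kind. Finally, for each chord in turn, delete it from
further families until its weight is exactly one. This last operation splits at
most one family into two copies per chord.
\end{proof}

\subsection{Chains, spans, and gaps}

By symmetry it suffices to treat left fan families. A \emph{chain} is a nonempty
set of pairwise nested chords with a common left block $a$. Let $b_1>\cdots>b_p$ be
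its distinct right blocks. Its \emph{span} is $(a,b_1)$, and its \emph{gaps} are
\[
  (b_2,b_1),\ (b_3,b_2),\ \ldots,\ (b_p,b_{p-1}),\ (a,b_p).
\]
A span $(a',b')$ \emph{lies in} a pair $(u,v)$ if $u<a'<b'<v$.

Grouping a left fan family by left block partitions it into chains. By (a) and (b),
different chains use disjoint sets of blocks. Their outermost chords do not cross,
so any two spans are disjoint or one lies in the other. In the second case, the
inner span lies in a gap of the outer chain. Otherwise, some chord of the outer
chain would end strictly inside the inner span and would cross the outermost chord
of the inner chain.

Fix an exact cover of a set of chords by left fan families, of value at most
$\kappa$. Counting each family with its weight, let $s(a,b)$ be the number of
chains with span $(a,b)$, and let $g(u,v)$ be the number of chains with gap
$(u,v)$. For an integral partition of the same chords into chains, write
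$\hat s(a,b)$ and $\hat g(u,v)$ for the corresponding numbers. These counts are
zero for pairs that do not occur.

\subsection{Consistency and gluing}

The following lemma is our counterpart of the gluing lemma of \cite{TX26}. A
partition into chains can be completed to a coloring whenever its counts nearly
agree with those of the fractional cover. The chains themselves need not occur in
that cover. Put $q:=(M+2)^2$, an upper bound on the number of pairs $(u,v)$ with
$0\le u<v\le M+1$.

\begin{lemma}\label{lem:gluing}
Suppose that a partition into chains satisfies, for some $\Delta\ge0$ and all pairs,
\[
  \hat s(a,b)\le s(a,b)+\Delta,\qquad \hat g(u,v)\ge g(u,v)-\Delta.
\]
Then its chords can be colored in polynomial time with at most
$\kappa+2q(\Delta+q)$ colors.
\end{lemma}

\begin{proof}
A \emph{slot} of type $(u,v)$ can hold one chain whose span lies in $(u,v)$. Every
gap of a chain is a slot of the corresponding type. A chain with span $(a,b)$ that
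is held by a slot of type $(u,v)$ also creates a \emph{residual slot} of type
$(b,v)$.

We first place the chains of one fan family in slots. Give the family a \emph{root
slot} of type $(0,M+1)$. If the span of a chain lies in no other span, its
\emph{home} is the root slot. Otherwise, take the smallest other span in which it
lies; its home is the gap of that chain in which it lies. Chains with the same home
have disjoint spans. Put the leftmost of them in the home slot, and put each later
one in the residual slot of the preceding one. No slot is used twice.

Counting families with their weights, let $y(u,v,a,b)$ be the number of chains with
span $(a,b)$ that are held by slots of type $(u,v)$. Then
\begin{align}
  \sum_{u,v}y(u,v,a,b)&=s(a,b),\label{eq:demand}\\
  \sum_{a,b}y(u,v,a,b)&\le\kappa\,\mathbf1\{(u,v)=(0,M+1)\}+g(u,v)
      +\sum_{u',a}y(u',v,a,u).\label{eq:supply}
\end{align}
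The three terms on the right of~\eqref{eq:supply} account for root slots, gaps, and
residual slots.

Now consider the integral partition. For every $(u,v,a,b)$, give the \emph{label}
$(u,v)$ to $\lfloor y(u,v,a,b)\rfloor$ chains with span $(a,b)$, using each chain
at most once. If there are too few chains, add dummy chains that have this span but
no chords and no gaps. By~\eqref{eq:demand}, at most $\Delta+q$ chains of each span
remain unlabelled. Give each unlabelled chain its own color.

Every chain contributes its gaps as slots. A chain with span $(a,b)$ and label
$(u,v)$ also contributes a residual slot of type $(b,v)$. The number of slots of
type $(u,v)$ is thus
\[
  \hat g(u,v)+\sum_{u',a}\lfloor y(u',v,a,u)\rfloor
  \ge g(u,v)+\sum_{u',a}y(u',v,a,u)-\Delta-q.
\]
By~\eqref{eq:supply}, this falls short of the number of chains labelled $(u,v)$ by
at most $\Delta+q$, plus $\kappa$ for the root type. Make up each shortfall with
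extra slots of that type, and give every extra slot its own color. At most
$\kappa+2q(\Delta+q)$ colors have been introduced.

Put the labelled chains in distinct slots of the types given by their labels. A
labelled chain inherits the color of its slot, and a contributed slot inherits the
color of the chain that contributed it. Call $v-u$ the \emph{width} of a slot of
type $(u,v)$. A labelled chain contributes only slots narrower than the one that
holds it. Hence inheritance has no cycles, and every chain receives a color.

We claim that the chords descending from a slot of type $(u,v)$ are noncrossing and
have all their endpoints in $B_{u+1},\ldots,B_{v-1}$. Use induction on the width.
These chords consist of the chain held by the slot and the descendants of that
chain's gaps and residual slot. By induction, each set of descendants is
noncrossing and is confined to its own range of consecutive blocks. These ranges
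are disjoint and contain no endpoint of the chain. This proves the claim. The same
argument applies to an unlabelled chain and the descendants of its gaps. Every
color class is therefore noncrossing.
\end{proof}

\section{Rounding the fractional coloring}\label{sec:rounding}

Algorithm~\ref{alg:batch} colors one batch. Its last step also returns the
information that Section~\ref{sec:implementation} needs in order to reuse colors.

\begin{algorithm}[htbp]
\caption{Coloring a batch}\label{alg:batch}
\begin{enumerate}[leftmargin=2em,nosep]
\item[] \textbf{Input:} A batch and the fixed fractional coloring.
\item[] \textbf{Output:} A coloring of the batch, with strands and marked points
for each band.
\item Split the batch into two parts by Lemma~\ref{lem:fans}.
\item In the left part, form the fractional matching of chords to their successors.
Round it by Lemma~\ref{lem:matching} to obtain a partition into chains.
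\item Glue these chains into color classes by Lemma~\ref{lem:gluing}.
\item Repeat Steps 2 and 3 for the mirror image of the right part, using new colors.
\item Recolor by Lemma~\ref{lem:sorting} and return the result.
\end{enumerate}
\end{algorithm}

\subsection{Matchings with prescribed counts}

A \emph{fractional matching} gives nonnegative weights to edges, with total weight
at most one at each vertex.

\begin{lemma}\label{lem:matching}
Let $x$ be a rational fractional matching in a bipartite graph whose edges are
divided into $m$ types. Each type is either \emph{plain} or \emph{special}, and no
vertex meets edges of two different plain types. Suppose that the special edges
have total weight at most $\sigma$, where $\sigma\ge m$. In polynomial time, one
can find a matching whose number of edges of each type differs from the $x$-weight
of that type by at most $20\sqrt{m\sigma}$.
\end{lemma}

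\begin{proof}
Replace $x$ by an extreme point of the polytope of fractional matchings that have
the same weight in every type. Keep all edges of weight one. Let $H$ be the graph
formed by the edges with $0<x_e<1$; it shares no vertex with a kept edge. A vertex
of $H$ is \emph{tight} if its total weight is one. Tight vertices have degree at
least two in $H$. Call a vertex \emph{regular} if it is tight and has degree two.

Let $t$ be the number of tight vertices, and let $\gamma$ be the number of
components of $H$ that are cycles of regular vertices. Since $H$ is bipartite, the
degree equations on each such cycle are linearly dependent. Extremality therefore
gives $|E(H)|\le t-\gamma+m$. Also,
\[
  2|E(H)|=2t+X,\qquad
  X:=\sum_{w\text{ tight}}(\deg_H w-2)+\sum_{w\text{ not tight}}\deg_H w.
\]
Hence $X+2\gamma\le2m$. The vertices that are not regular have total degree at most
$3X$. Delete all their edges, and delete one edge from each of the $\gamma$ cycles.
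This removes at most $3X+\gamma\le6m$ edges.

The remaining edges form paths. Both ends of a path are regular vertices that have
lost an edge, so there are at most $3X/2+\gamma\le3m$ paths. Along each path the
weights alternate between $\alpha$ and $1-\alpha$, for some $\alpha\le1/2$ that
depends on the path. Call the two alternating classes \emph{minor} and
\emph{major}, respectively.

Put $h:=\lceil\sqrt{\sigma/m}\rceil$. Divide each path into \emph{stretches} of
consecutive edges. Every stretch except the last has exactly $h$ special edges, and
the last has at most $h$. Write $\alpha_D$ for the value of $\alpha$ on stretch
$D$. Each special edge of $D$ has weight at least $\alpha_D$, so
\begin{equation}\label{eq:flips}
  \sum_D\alpha_D\le\frac{\sigma}{h}+3m.
\end{equation}

Let $d_D\in\mathbb Z^m$ record, for each type, the number of minor edges of $D$
minus the number of major edges. A special coordinate of $d_D$ has absolute value
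at most $h$. The plain edges of $D$ form at most $h+1$ runs. Each run has a single
type and alternates between minor and major edges, so it contributes at most one in
absolute value. Thus $\|d_D\|_\infty\le h+1$.

The vector of type weights on the paths equals the vector of major-edge counts plus
$\sum_D\alpha_Dd_D$. Choose an extreme point $\lambda$ of the system
\[
  \sum_D\lambda_Dd_D=\sum_D\alpha_Dd_D,\qquad
  \sum_D\lambda_D=\sum_D\alpha_D,\qquad 0\le\lambda_D\le1.
\]
It has at most $m+1$ fractional coordinates. Select the minor edges of each stretch
with $\lambda_D=1$, and the major edges of every other stretch. In each type, the
number selected differs from the weight on the paths by at most $(m+1)(h+1)$.

Two selected edges can share a vertex only at an end of a stretch with
$\lambda_D=1$. Delete one edge at each such vertex. By~\eqref{eq:flips}, at most
$2(\sigma/h+3m)$ edges are deleted. Together with the kept edges, the remaining
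edges form a matching. Since $\sigma\ge m$, we have $h+1\le3\sqrt{\sigma/m}$, and
the total error in each type is at most
\[
  6m+(m+1)(h+1)+\frac{2\sigma}{h}+6m
  \le12m+8\sqrt{m\sigma}\le20\sqrt{m\sigma}.\qedhere
\]
\end{proof}

\subsection{Coloring a batch}

\begin{lemma}\label{lem:batch}
There is an absolute integer constant $c\ge1$ such that every batch can be colored
in polynomial time with at most $ck$ colors.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fans} and symmetry, it suffices to color a set of chords that has
an exact cover by left fan families of value at most $\kappa:=4k$.

Form a bipartite graph with an \emph{outer copy} and an \emph{inner copy} of each
chord. Join the outer copy of $e$ to the inner copy of $f$ when $e$ and $f$ have
the same left block and $f\subsetneq e$. A matching in this graph partitions the
chords into chains: each matched pair consists of a chord and its \emph{successor},
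the next chord inward. Conversely, the chains of a fan family define a matching.
Summing these matchings with the weights of the cover gives a vector $x$. It is a
fractional matching because every chord has weight exactly one.

If $e$ is in band $(a,b)$ and $f$ is in band $(a,b')$, give their edge the type
$(a,b,b')$. Here $a<b'\le b$. The type is plain when $b'=b$ and special otherwise.
Allowing empty types, we take $m=M^3$. A copy of a chord meets only the plain type
of its own band.

In one fan family, different special edges lead to different bands. By (b), these
bands have different right blocks. A family therefore has at most $M$ special
edges, and we may take $\sigma:=\kappa M+M^3$. Lemma~\ref{lem:matching} gives a
matching whose type counts have error at most
\[
  \Delta_0:=20\sqrt{M^3(\kappa M+M^3)}=O(M^2\sqrt k+M^3).
\]

Let $n(a,b)$ be the number of chords in band $(a,b)$, and let $x(a,b,b')$ be the
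weight of type $(a,b,b')$. A chain's span is the band of its one chord without a
predecessor. Its gaps come from its special edges and from its one chord without a
successor. Consequently,
\begin{align*}
  s(a,b)&=n(a,b)-\sum_{b''\ge b}x(a,b'',b),\\
  g(u,v)&=\sum_{a<u}x(a,v,u)+n(u,v)-\sum_{u<b'\le v}x(u,v,b').
\end{align*}
The same identities express $\hat s$ and $\hat g$ through the type counts of the
integral matching. Each identity involves at most $2M$ types. Thus
Lemma~\ref{lem:gluing} applies with $\Delta=2M\Delta_0$, and it uses
\[
  \kappa+2q(\Delta+q)=4k+O(M^5\sqrt k+M^6)=O(k)
\]
colors. The last step uses $M\le2k^{1/10}$.
\end{proof}

For the rest of the paper, write $K:=ck$.

\subsection{Sorting the colors within a band}

Let $J$ be an open interval. If a chord has exactly one endpoint in $J$, call that
endpoint \emph{inner} and the other \emph{outer}. The chord \emph{leaves} $J$ on
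the side of its outer endpoint. A \emph{strand} is a set of chords of one color.

Consider a list $T_1,\ldots,T_p$ of disjoint strands. Suppose that all their chords
with an endpoint in $J$ leave $J$, and do so on the same side. The list is
\emph{sorted on $J$} if it has the following property.
\begin{quote}
Let $i<j$, and let $e\in T_j$ have its inner endpoint in $J$. Among the chords of
$T_i$ whose inner endpoints lie in $J$ and to the left of that of $e$, let $f$ be
the one with the rightmost inner endpoint. If $f$ exists, then its outer endpoint
lies to the left of the outer endpoint of $e$.
\end{quote}
In this situation $f$ crosses $e$. A sublist of a sorted list is sorted.

We now sort each band by a greedy rule, in the manner of patience sorting
\cite{AD99}.

\begin{lemma}\label{lem:sorting}
A batch colored with at most $K$ colors can be recolored in polynomial time, using
at most $K$ colors, so that the following holds. Each band has a list of at most
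$3K^2$ disjoint strands, and at most $5K^2$ \emph{marked points} in each of its two
blocks, such that
\begin{enumerate}[label=(\roman*),nosep]
\item every chord of the band belongs to a strand or has both endpoints marked;
\item the list is sorted on every open interval that is contained in one of the two
blocks and contains no marked point of the band.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent each color class as a forest. The \emph{parent} of a chord is the
smallest other chord of the class that contains it. The chords of one color in one
band are nested. Call the outermost a \emph{head} and the innermost a \emph{tail}.
A band has at most $K$ heads and at most $K$ tails.

Let $e\supset f$ be consecutive chords of one color in one band. Any chord between
them would be in the same band, so $e$ is the parent of $f$. Any other child of $e$
would lie in $(\ell_e,\ell_f)$ or in $(r_f,r_e)$, and hence within one block. A
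batch has no such chord. Thus $f$ is the only child of $e$. The parent relation
therefore gives a bijection from the non-heads of the band to its non-tails.

We may replace this bijection, in every band, by any other bijection that assigns
each non-head a parent strictly containing it. Afterwards, give each chord the
color of its root. The roots are unchanged, and so is every set of two or more
siblings. Two chords of the same color are then either nested, or contained in
disjoint siblings or disjoint roots. The new coloring is valid.

Choose the bijection in a band as follows. Process its chords by increasing left
endpoint, and maintain a set of open \emph{piles}. The \emph{top} of a pile is its
most recent chord. A head opens a new pile. Any other chord $e$ is added to the
open pile whose top has the smallest right endpoint greater than $r_e$, and that
top becomes its parent. A pile closes when it receives a tail.

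This rule never gets stuck. Suppose that some valid bijection agrees with all
choices made before $e$. It assigns $e$ a parent $f$ that is currently a top, so
the rule finds a top $f^*$ with $r_e<r_{f^*}\le r_f$. If $f^*\ne f$, the bijection
assigns $f^*$ to some later chord $e^*$. Then
$\ell_f<\ell_e<\ell_{e^*}$ and $r_{e^*}<r_{f^*}<r_f$, so $f$ contains $e^*$.
Exchanging the two parents gives a valid bijection that also agrees with the choice
for $e$.

Each pile is nested and monochromatic. Order the open piles by the right endpoints
of their tops. The rule has the following consequence.
\begin{quote}
($*$) When a non-head $e$ is added to a pile, the top $t$ of every earlier open
pile satisfies $\ell_t<\ell_e$ and $r_t<r_e$.
\end{quote}
In particular, adding $e$ does not change the order of the open piles.

The left endpoints of the heads and tails cut the left block into at most $2K+1$
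open intervals, called \emph{phases}. During a phase, the open piles and their
order are fixed. For each phase and each open pile, form a strand from the chords
added to that pile during that phase. List the strands by phase from left to right,
and within a phase by the order of the piles. There are at most
$K(2K+1)\le3K^2$ strands.

Mark both endpoints of every head and tail. Also mark the right endpoint of every
chord that is the top of an open pile at the start of a phase. Each block has at
most $2K+K(2K+1)\le5K^2$ marked points, and (i) holds.

For (ii), let $J$ contain no marked point, and take $i<j$, $e\in T_j$, and
$f\in T_i$ as in the definition of a sorted list.

First let $J$ lie in the left block. Then $J$ lies in one phase, and $f$ is the top
of its pile when $e$ is added. Property ($*$) gives $r_f<r_e$, as required.

Now let $J$ lie in the right block. We must show that $\ell_f<\ell_e$. This is
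immediate if $T_i$ belongs to an earlier phase than $T_j$. Otherwise, let $t$ be
the top of the pile of $T_i$ when $e$ is added. By ($*$), we have $\ell_t<\ell_e$
and $r_t<r_e$. If $t\notin T_i$, then $t$ was already the top at the start of the
phase. It therefore contains $f$, and $r_f<r_t<r_e$ places the marked point $r_t$
in $J$, a contradiction. Hence $t\in T_i$. The choice of $f$ gives $r_f\ge r_t$,
and the pile is nested, so $\ell_f\le\ell_t<\ell_e$.
\end{proof}

\section{Implementation and approximation guarantee}\label{sec:implementation}

We use the pillar recursion of \cite{DM21,Davies22}, with batches in place of
binary subdivision. Choose an absolute integer constant $R\ge42$ such that
$2^{R-42}\ge43R^2c^4$, and set
\[
  P:=3k+3RMK^2,\qquad Z:=5RMK^2.
\]
Since $K=ck$, $k\le M^{10}$, and $M\ge2$, we have
\begin{equation}\label{eq:windows}
  (Z+1)(P+1)+1\le43R^2M^2K^4\le43R^2c^4M^{42}\le M^R.
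\end{equation}
The algorithm uses a single palette of $3k+2RK$ colors.

\subsection{Segments and their invariant}

A \emph{segment} is an open interval $I$ on which the algorithm is called. It comes
with a set of disjoint strands and a set of marked points. We maintain three
conditions.
\begin{enumerate}[label=(I\arabic*),leftmargin=3em]
\item Every chord with both endpoints in $I$ is uncolored. Every chord with exactly
one endpoint in $I$ is colored, and these chords use at most $3k+RK$ colors.
\item There are at most $P$ strands and at most $Z$ marked points. Each marked
point is an endpoint of a colored chord. The strands consist of the colored chords
that have an unmarked endpoint in $I$, and possibly some whose endpoint in $I$ is
marked. All chords of one strand leave $I$ on the same side.
\item The strands leaving on the left form one list, and those leaving on the right
form another. Both lists are sorted on every open subinterval of $I$ that contains
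no marked point.
\end{enumerate}
Initially $I$ is the whole line, with no strands and no marked points.

\subsection{Controlling the number of windows}

A strand \emph{meets} a subinterval of $I$ if one of its chords has an endpoint
there. The next lemma is the reason for sorting the colors.

\begin{lemma}\label{lem:incidence}
Let $T_1,\ldots,T_p$ be sorted on $J$, and let $W_1,\ldots,W_N$ be disjoint
subintervals of $J$, listed from left to right. There are at most $k(N+p)$ pairs
$(t,i)$ such that $T_i$ meets $W_t$.
\end{lemma}

\begin{proof}
The difference $t-i$ takes at most $N+p$ values. If the bound fails, then $k+1$
such pairs have the same difference. We may write them as
$(t_1,i_1),\ldots,(t_{k+1},i_{k+1})$, with both coordinates strictly increasing.Choose $e_{k+1}\in T_{i_{k+1}}$ with inner endpoint in $W_{t_{k+1}}$. For
$h=k,\ldots,1$, suppose that the inner endpoint of $e_{h+1}$ lies in $W_{t_{h+1}}$
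or further right. Let $e_h$ be the chord of $T_{i_h}$ whose inner endpoint is the
last one in $J$ before that of $e_{h+1}$. Since $T_{i_h}$ meets $W_{t_h}$, this
chord exists, and its inner endpoint lies in $W_{t_h}$ or further right. Since the
list is sorted, its outer endpoint precedes that of $e_{h+1}$.

Both the inner and the outer endpoints of $e_1,\ldots,e_{k+1}$ increase, and all
these chords leave $J$ on the same side. They therefore cross pairwise. This
contradicts $\omega\le k$.
\end{proof}

\begin{lemma}\label{lem:pillars}
Suppose that $I$ satisfies the invariant and contains an uncolored chord. In
polynomial time, one can choose a set of \emph{pillars} that cuts $I$ into at most
$M^R$ open \emph{windows} so that
\begin{enumerate}[label=(\roman*),nosep]
\item no window contains a marked point, and fewer than $3k$ strands meet each
window;
\item no pillar is an endpoint of an uncolored chord, and some uncolored chord
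contains a pillar.
\end{enumerate}
\end{lemma}

\begin{proof}
Make every marked point of $I$ a pillar. This leaves at most $Z+1$ open intervals.
Sweep each such interval $J$ from left to right, counting the distinct strands met
since the last pillar. When an endpoint raises this count to $3k$, put a pillar at
that endpoint and reset the count.

Suppose that the sweep puts $N$ pillars in $J$. Each of them is the right end of a
half-open interval that meets $3k$ strands, and these intervals are disjoint.
Applying Lemma~\ref{lem:incidence} to the two lists in (I3) gives
$3kN\le k(2N+P)$. Hence $N\le P$.

Finally, add one pillar inside an uncolored chord of $I$, at a point that is not an
endpoint of any chord. There are at most $(Z+1)(P+1)+1$ windows, which is at most
$M^R$ by~\eqref{eq:windows}. All other pillars are endpoints of colored chords.
Since endpoints are distinct, (ii) follows.
\end{proof}

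\subsection{Completion of the guarantee}

Number the windows of $I$ from left to right, starting at zero, and write their
numbers with $R$ digits in base $M$. Suppose that an uncolored chord of $I$ has its
endpoints in different windows. Its \emph{round} is the first digit position at
which their numbers differ.

The chords of round $t$ whose window numbers have a given common prefix of length
$t-1$ form a batch. For each value of the next digit, its block is the smallest
open interval containing all windows with the extended prefix. Different batches of
one round lie in disjoint intervals. Algorithm~\ref{alg:whole} colors these batches
and recurses.

\begin{algorithm}[htbp]
\caption{Coloring the chords inside a segment}\label{alg:whole}
\begin{enumerate}[leftmargin=2em,nosep]
\item[] \textbf{Input:} A segment $I$, with strands and marked points satisfying
(I1)--(I3).
\item[] \textbf{Output:} Colors for all chords with both endpoints in $I$.
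\item If there is no such chord, return.
\item Choose pillars and windows by Lemma~\ref{lem:pillars}.
\item Choose $R$ disjoint sets of $K$ colors that do not occur on any chord with
exactly one endpoint in $I$.
\item For $t=1,\ldots,R$, apply Algorithm~\ref{alg:batch} to each nonempty batch of
round $t$, using the $t$-th set of colors.
\item For each window $W$, collect the old and new strands that meet $W$, and
restrict them to their chords with an endpoint in $W$. Collect the new marked
points in $W$ from the bands whose blocks include one containing $W$. Recurse on
$W$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:invariant}
If $I$ satisfies (I1)--(I3), then Step 3 is possible, and every window $W$
satisfies (I1)--(I3) in Step 5.
\end{lemma}

\begin{proof}
The palette has $3k+2RK$ colors. By (I1), Step 3 must avoid at most $3k+RK$ of
them, so it is possible.

Call a chord \emph{old} if it was colored before this call, and \emph{new} if it is
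colored in Step 4. A chord with both endpoints in $W$ remains uncolored. A chord
with exactly one endpoint in $W$ either leaves $I$ and is old, or ends in another
window and is new. Since $W$ contains no old marked point, every old chord with an
endpoint in $W$ belongs to an old strand. Fewer than $3k$ old strands meet $W$, and
the new chords use at most $RK$ colors. This proves (I1).

In each round, the new chords with an endpoint in $W$ belong to a single batch, and
$W$ lies in one block of that batch. They therefore belong to fewer than $RM$ bands
in total. By Lemma~\ref{lem:sorting}, these bands supply at most $3RMK^2$ strands
and at most $5RMK^2$ marked points in $W$. Every new chord with an unmarked
endpoint in $W$ lies in one of these strands, and the chords of one band leave $W$
on the same side. Adding the old strands proves (I2).

For each of these bands, call the block that does not contain $W$ its \emph{outer
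block}. Within one round, different bands have different outer blocks. The blocks
of later rounds lie inside the block that contains $W$. Thus all the outer blocks
are pairwise disjoint. They lie inside $I$, whereas the outer endpoints of the old
strands lie outside $I$.

On each side of $W$, concatenate the lists of the bands in the left-to-right order
of their outer blocks. On the left side, put the old list first; on the right side,
put it last. Let $J\subseteq W$ be an open interval with no marked point. Each
constituent list is sorted on $J$, by Lemma~\ref{lem:sorting} or by (I3) for $I$.
For two strands from different constituent lists, all outer endpoints of the
earlier strand precede all outer endpoints of the later one. The concatenated lists
are therefore sorted on $J$, which proves (I3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the fractional coloring and call Algorithm~\ref{alg:whole} on the whole
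line. By Lemma~\ref{lem:invariant}, the invariant holds in every call.

Consider a chord $e$ colored in the call on $I$. A previously colored chord that
crosses $e$ has an endpoint in $I$. If it was colored before this call, then by
(I1) it has exactly one endpoint in $I$, and Step 3 avoids its color. Within the
call, different rounds use disjoint colors, different batches of one round do not
cross, and each batch is colored validly. Thus crossing chords receive different
colors.

Every call that passes Step 1 colors at least one chord, by
Lemma~\ref{lem:pillars}(ii). Each chord that it leaves uncolored lies in one of its
windows. Hence all chords are eventually colored, and at most $n$ calls pass
Step 1. Each such call has at most $2n+2$ windows and at most $n$ nonempty batches.
Since $k\le n$, it takes polynomial time. All steps are deterministic.

The number of colors is at most
\[
  3k+2RK=(3+2Rc)\lceil\chi_f\rceil.
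\]
As $\lceil\chi_f\rceil\le\chi$, the theorem holds with $C=3+2Rc$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Circle graphs can be colored in polynomial time with a constant multiple of the
optimal number of colors. Their fractional chromatic number determines their
chromatic number up to a constant factor, although their clique number does not.
The proof has two parts. On few blocks, counts indexed by triples carry enough
information to glue chains into color classes, and a matching can nearly preserve
these counts. Sorting the resulting colors then extends the bound to arbitrary
instances.

The main remaining task is to reduce the constant. The proof of
Lemma~\ref{lem:batch} colors a batch with $8k+O(M^5\sqrt k+M^6)$ colors, and most
of the further loss comes from giving each round its own colors. Coordinating the
rounds through additional gap counts may reduce this loss. It would also be
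interesting to know whether $\chi=O(\chi_f)$ holds for polygon-circle graphs, where
one vertex can have endpoints in many blocks.

\end{document}
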